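\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\D}{\mathcal D}
\newcommand{\n}{\mathbf n}
\DeclareMathOperator{\dv}{div}

\newtheorem*{remarks}{Remarks}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title[Breathers for gravity water waves]{Local energy decay and nonexistence of breathers for gravity water waves of finite amplitude}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study three-dimensional gravity water waves of arbitrary finite energy whose surface is inclined by less than $30^\circ$. We show that the local energy decays in time average along every ray whose velocity is not a group velocity of the linearized problem, that is, at zero speed and at critical or supercritical speed. In particular there are no breathers with these velocities. In two dimensions the same holds at zero and at critical speed, for inclinations up to about $41.8^\circ$.
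\end{abstract}

\maketitle

\section{Introduction.}

This paper is about the gravity water wave system
\begin{equation}\label{WW}
\begin{cases}
\Delta_{x,y}\phi=0 &\text{in } \Omega_t=\{(x,y)\in\R^d\times\R:\ -h<y<\eta(t,x)\},\\
\partial_y\phi=0 &\text{on } y=-h,\\
\partial_t\eta=\partial_y\phi-\nabla\eta\cdot\nabla\phi &\text{on } y=\eta,\\
\partial_t\phi+\frac12|\nabla_{x,y}\phi|^2+g\eta=0 &\text{on } y=\eta,
\end{cases}
\end{equation}
where $d=1$ or $2$, $\nabla=\nabla_x$, $g>0$ and $0<h\le\infty$. The second line is dropped if $h=\infty$. The system describes the irrotational motion of an ideal fluid in $d+1$ dimensions under a free surface. We write
\[
u=(v,w)=(\nabla\phi,\partial_y\phi)
\]
for the velocity. By a \emph{solution} we mean a pair $(\eta,\phi)$, of class $C^2$ in all variables up to the boundary, such that
\[
\frac12\int_{\Omega_t}|u|^2\,dxdy+\frac g2\int_{\R^d}\eta^2\,dx\le E<\infty\qquad\text{for all }t.
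\]
Linear waves have frequency $\sqrt{g|\xi|\tanh(h|\xi|)}$, so their group velocities fill the set
\begin{equation}\label{group}
\{c\in\R^d:\ 0<|c|<\sqrt{gh}\}.
\end{equation}

A basic question on the long time behavior of \eqref{WW} is whether energy can stay together and travel as a localized structure. For structures of permanent form the answer is known. Solitary waves exist when $d=1$ and $h<\infty$, at speeds larger than $\sqrt{gh}$ \cite{AmTo}, and they do not exist when $d=1$ and $h=\infty$ \cite{Hur,IfTa}. When $d=2$, Craig \cite{Cr} excluded solitary waves of one sign, and Lokharu and Nilsson \cite{LoNi} have recently removed the sign condition.

The next candidates are \emph{breathers}, that is, solutions of finite energy for which, with some $P>0$ and $c\in\R^d$,
\begin{equation}\label{breather}
\eta(t+P,x+cP)=\eta(t,x),\qquad u(t+P,x+cP,y)=u(t,x,y).
\end{equation}
A related model is the KP-II equation, which governs small long waves with speed near $\sqrt{gh}$. There solitary waves were excluded by de Bouard and Saut \cite{BoSa}, and time dependent localized solutions by de Bouard and Martel \cite{BoMa}. For \eqref{WW} itself the available decay results are perturbative. Small localized data disperse when $d=2$ \cite{GMS,Wu,Wa}; see \cite{IPT} for global solutions with small nonlocalized data. When $d=1$, Alazard, Ifrim and Tataru \cite{AIT} proved a Morawetz inequality for solutions that stay small in a scale invariant norm. We know of no local energy decay result for large solutions of \eqref{WW}, and of no result on moving breathers of finite amplitude.

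We treat all velocities outside \eqref{group} when $d=2$. The energy, the velocity field and the curvature may be arbitrarily large. Apart from a bound on the depth of the troughs when $h<\infty$, we assume only that for some $\kappa\in(0,1)$
\begin{equation}\label{slope}
|\nabla\eta|\le\kappa L_d,\qquad L_d=\frac{2}{\sqrt{d(d+4)}}.
\end{equation}
Thus $L_2=\tan30^\circ$ and $L_1\approx\tan41.8^\circ$. Given $c\in\R^d$ and $R>0$, put
\[
Q_R=\{x:|x-ct|\le R\},\qquad D_R=\{(x,y)\in\Omega_t:\ x\in Q_R,\ y\ge-R\},
\]
\[
\E_R(t)=\frac12\int_{D_R}|u|^2\,dxdy+\frac g2\int_{Q_R}\eta^2\,dx .
\]
In the following statements the positive constants $C$, $R_0$ and $\gamma$ depend only on $g,h,\kappa,E$ and $|c|$.

\begin{theorem}\label{Main1}
Let $d=1$ or $2$, $0<h\le\infty$ and $c=0$. Let $(\eta,\phi)$ be a solution on $[0,T]$ satisfying \eqref{slope}, and $\eta\ge-2\kappa h/(d+4)$ if $h<\infty$. Then, with $\alpha=1+d/4$,
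\[
\frac1T\int_0^T\E_R(t)\,dt\le C\Big(\frac{R^\alpha}{T}\Big)^\gamma\qquad\text{for all }R\ge R_0.
\]
If also $\|\nabla\eta(t)\|_{L^2}\le M$ for all $t$, one can take $\alpha=1$, with constants depending on $M$ as well.
\end{theorem}

\begin{theorem}\label{Main2}
Let $h<\infty$. Assume that $d=2$ and $|c|\ge\sqrt{gh}$, or that $d=1$ and $|c|=\sqrt{gh}$. Let $(\eta,\phi)$ be a solution on $[0,T]$ satisfying \eqref{slope} and $\eta\ge-\kappa h$. Then
\[
\frac1T\int_0^T\E_R(t)\,dt\le C\Big(\log\frac{\log T}{\log R}\Big)^{-1/2}\qquad\text{whenever }R_0\le R\le T^{1/4}.
\]
\end{theorem}

\begin{theorem}\label{Main3}
Suppose that the hypotheses of Theorem \ref{Main1} or of Theorem \ref{Main2} hold on $[0,\infty)$.
\begin{enumerate}
\item[(i)] Let $x_0(t)$ be a continuous curve with $x_0(t)-ct=O(t^\epsilon)$ as $t\to\infty$, for every $\epsilon>0$. For each $R>0$, the average over $[0,T]$ of the energy in $\{|x-x_0(t)|\le R,\ y\ge-R\}$ tends to zero as $T\to\infty$.
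\item[(ii)] If \eqref{breather} holds, then $\eta\equiv0$ and $u\equiv0$.
\end{enumerate}
\end{theorem}

\begin{remarks}\hskip10pt
\begin{enumerate}
\item[a)] The proof of Theorem \ref{Main2} uses the idea behind the unique continuation theorem of Fonseca, Rodr\'iguez-Blanco and Sandoval \cite{FRS} for the regularized Benjamin-Ono equation. There the linear symbol is singular at $\xi=0$, decay forces the coefficient of the singularity to vanish, and this coefficient involves the zero Fourier mode of the nonlinearity, which has a sign. For a breather of \eqref{WW}, the time average in the moving frame formally satisfies
\[
\big(gh|\xi|^2-(c\cdot\xi)^2\big)\widehat\eta(\xi)=-\xi\cdot\widehat\Sigma(\xi)\xi+\text{terms of higher order in }\xi,
\]
where $\Sigma$ is the radiation stress of \cite{LoSt}. One therefore expects $\nu\cdot\widehat\Sigma(0)\nu=0$ for the unit vectors with $c\cdot\nu=\sqrt{gh}$. Proposition \ref{zeromode} is a rigorous form of this in the energy class. The sign appears only after a combination with other identities, see \eqref{key}. A similar argument was used by Gravejat \cite{Gr} for supersonic traveling waves of the Gross-Pitaevskii equation. Functionals linear in the solution were used against breathers of KdV type equations by Mu\~noz and Ponce \cite{MuPo}.

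\item[b)] The global forms of the identities behind Theorem \ref{Main1} are known. They go back to Benjamin and Olver \cite{BeOl}; see also Alazard and Zuily \cite{AlZu}. Alazard \cite{Al} combined such identities with a bound on the slope to prove observability in a tank. What is new in Theorem \ref{Main1} is the local decay estimate in the energy class, under the condition \eqref{slope}. For small two-dimensional waves the conclusion of \cite{AIT} is stronger.

\item[c)] For $d=1$, Theorem \ref{Main2} does not extend to supercritical speeds, since solitary waves are counterexamples. Part (i) of Theorem \ref{Main3} also excludes quasi-periodic localized waves, and structures which retain only a part of the energy.

\item[d)] We do not settle the breather problem completely. Velocities in \eqref{group} and slopes beyond $L_d$ remain open, and we do not claim that $L_d$ is optimal. In particular the theorem of \cite{LoNi} for steady waves is not a special case of ours. The theorems are a priori statements and do not assert global existence.
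\end{enumerate}
\end{remarks}

\section{Preliminary results}

Throughout this section we assume \eqref{slope}. If $h<\infty$ we also assume $\eta\ge-\sigma h$, where $\sigma=2\kappa/(d+4)$ for Theorem \ref{Main1} and $\sigma=\kappa$ for Theorem \ref{Main2}. We write
\[
\psi=\phi|_{y=\eta},\qquad v_b=v|_{y=-h},\qquad \n=(-\nabla\eta,1).
\]
If $h=\infty$, then $c=0$ and every term containing $v_b$ is to be omitted. The letter $C$, and the constants in $O(\cdot)$, are independent of $t$, $R$ and $T$. The symbols $\dv$ and $D$ refer to all the variables $(x,y)$.

\subsection{Two integral identities}

The conditions on the free surface give $\partial_t\eta=u\cdot\n$ and
\begin{equation}\label{psit}
\partial_t\psi=-g\eta-N,\qquad N=\Big(\tfrac12(|v|^2-w^2)+w\,v\cdot\nabla\eta\Big)\Big|_{y=\eta}.
\end{equation}

\begin{lemma}\label{identities}
{\rm(i)} If $Y\in C^1(\overline{\Omega_t})$ has bounded support, then
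\begin{equation}\label{rellich}
\int Y|_{y=\eta}\,N\,dx=\int_{\Omega_t}\Big(\tfrac12(|v|^2-w^2)\partial_yY-w\,v\cdot\nabla Y\Big)+\frac12\int Y|_{y=-h}|v_b|^2\,dx .
\end{equation}
{\rm(ii)} Let $X(t,x,y)$ be a smooth vector field with compact support in $(x,y)$ and vertical component $X_y$. Let $\beta=\beta(t)$ be of class $C^1$, and $\varphi=\phi-\beta$. Then
\begin{equation}\label{virial}
\begin{aligned}
\frac d{dt}\int(\varphi X)|_{y=\eta}\cdot\n\,dx
&=\int_{\Omega_t}\Big(u\cdot(DX)u+\tfrac12|u|^2\dv X+\varphi\,u\cdot D\dv X\Big)\\
&\quad-\frac12\int X_y|_{y=-h}|v_b|^2\,dx\\
&\quad+\int\big(\varphi\,\partial_tX-(g\eta+\beta')X\big)\big|_{y=\eta}\cdot\n\,dx .
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
The field $\big(-wv,\frac12(|v|^2-w^2)\big)$ is divergence free because $\phi$ is harmonic, and its scalar product with $\n$ on the surface is $N$. Multiplying it by $Y$ and applying the divergence theorem gives (i).

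For a $C^1$ field $Z$ with bounded support, an integration by parts in the term containing $\nabla\partial_t\eta$ shows that
\[
\frac d{dt}\int Z|_{y=\eta}\cdot\n\,dx=\int\big(\partial_tZ\cdot\n+\partial_t\eta\,\dv Z\big)\big|_{y=\eta}\,dx .
\]
Take $Z=\varphi X$ and use the two surface conditions in \eqref{WW}. We obtain the last line of \eqref{virial}, plus the flux through the free surface of
\[
G=(u\cdot X+\varphi\dv X)\,u-\tfrac12|u|^2X .
\]
The divergence of $G$ is the first integrand on the right of \eqref{virial}, and its outward flux through the bottom is $\frac12\int X_y|v_b|^2\,dx$. This proves (ii).
\end{proof}

\subsection{Local bounds}

Since $|\nabla\eta|\le1$, the inequality $|\eta|\ge a/2$ holds on a ball of radius $a/2$ around any point where $|\eta|=a$. Hence $ga^{d+2}\le CE$, and $\eta$ is uniformly bounded. We fix $R_0\ge3$ with $R_0>\sup|\eta|$, and with $R_0>h$ if $h<\infty$. From now on $R\ge R_0$.

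Let $\theta\in C_0^\infty(-2,2)$ be such that $0\le\theta\le1$ and $\theta=1$ on $[-1,1]$, and set
\[
\chi=\theta(|x-ct|/R)\,\theta(y/R).
\]
In the fluid, $\chi=1$ on $D_R$ and $\chi=0$ outside $D_{2R}$. The factor $\theta(y/R)$ equals one near the free surface, and in the whole fluid if $h<\infty$. We work with the enlarged local energy
\[
\G_R(t)=\int_{D_R}|u|^2+\frac g2\int_{Q_R}\eta^2+h\int_{Q_R}|v_b|^2\ \ge\ \E_R(t),\qquad \D_R=\G_{2R}-\G_R .
\]

\begin{lemma}\label{slopelemma}
We have
\begin{equation}\label{R0}
\int_{D_R}(w^2-|v|^2)+(1-\sigma)h\int_{Q_R}|v_b|^2\le2\kappa L_d\int_{D_R}|v||w|+C\int_{D_{2R}\setminus D_R}|u|^2 .
\end{equation}
In particular $\G_R(t)\le C$.
\end{lemma}

\begin{proof}
Apply \eqref{rellich} with $Y=\chi\,(y-\eta)$. This function vanishes on the surface and has bounded gradient. On $D_R$ we have $\partial_yY=1$ and $\nabla Y=-\nabla\eta$. Therefore
\[
\int_{D_R}(w^2-|v|^2)+\int\chi\,(h+\eta)|v_b|^2\,dx=2\int_{D_R}w\,v\cdot\nabla\eta+O\Big(\int_{D_{2R}\setminus D_R}|u|^2\Big),
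\]
and \eqref{R0} follows. It bounds the bottom term of $\G_R$ by $CE$.
\end{proof}

The energy does not control $\phi$ itself, so we subtract a local mean. Fix a smooth function $\rho$ supported in $\{1<|z|<2\}\subset\R^d$ with $\int\rho=1$, and put
\[
\rho_R=R^{-d}\rho\big((x-ct)/R\big),\qquad\beta(t)=\int\rho_R\,\psi\,dx .
\]

\begin{lemma}\label{potential}
With this choice of $\beta$,
\begin{gather}
\|\phi-\beta\|_{L^2(D_{2R})}+\|\psi-\beta\|_{L^2(Q_{2R})}\le CR\,\G_{2R}^{1/2},\label{poincare}\\
|\beta'|\le CR^{-d/2}\,\D_R^{1/2}.\label{betaprime}
\end{gather}
\end{lemma}

\begin{proof}
If $h<\infty$, let $H=h$ and let $\Phi(x)$ be the mean of $\phi(x,\cdot)$ over $-h<y<-\sigma h$. If $h=\infty$, let $H=R$ and take the mean over $-2R<y<-R$. The vertical sections of $D_{2R}$ have length at most $CH$. If $k(x)$ is the integral of $|u|^2$ over such a section, then
\begin{equation}\label{Phi}
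|\nabla\Phi|^2\le Ck/H,\qquad|\phi-\Phi|^2\le CHk\quad\text{in }\overline{D_{2R}}.
\end{equation}
Poincar\'e's inequality gives $\|\Phi-\int\rho_R\Phi\|_{L^2(Q_{2R})}\le CR\|\nabla\Phi\|_{L^2(Q_{2R})}$. Moreover $|\beta-\int\rho_R\Phi|\le CR^{-d/2}\|\psi-\Phi\|_{L^2(Q_{2R})}$. Since $H\le R$, we get
\[
\|\Phi-\beta\|_{L^2(Q_{2R})}^2\le CR^2H^{-1}\G_{2R}.
\]
Together with \eqref{Phi}, this proves \eqref{poincare}.

By \eqref{psit},
\[
\beta'=-g\int\rho_R\,\eta-\int\rho_RN+\int\rho_R\,c\cdot\nabla\Phi-\int(\psi-\Phi)\,c\cdot\nabla\rho_R .
\]
Recall that $\rho_R$ is supported in $Q_{2R}\setminus Q_R$. The first term is at most $CR^{-d/2}\D_R^{1/2}$ in absolute value. So are the last two, by \eqref{Phi}, since they occur only when $H=h$. Finally, \eqref{rellich} with $Y=\rho_R\,\theta(y/R)$ gives $|\int\rho_RN|\le CR^{-d}\D_R$, which suffices because $\D_R\le C$.
\end{proof}

\subsection{Averaged estimates}

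Let $\langle\cdot\rangle$ denote the average over $t\in[0,T]$. For a unit vector $\nu\in\R^d$ set
\begin{gather*}
A_\nu=\Big\langle\int_{D_R}(v\cdot\nu)^2\Big\rangle,\qquad A=\Big\langle\int_{D_R}|v|^2\Big\rangle,\qquad B=\Big\langle\int_{D_R}w^2\Big\rangle,\\
V=\Big\langle\frac g2\int_{Q_R}\eta^2\Big\rangle,\qquad U=\Big\langle h\int_{Q_R}|v_b|^2\Big\rangle,
\end{gather*}
with $U=0$ if $h=\infty$. The function
\[
\mu(R)=\langle\G_R\rangle=A+B+V+U
\]
is nondecreasing, and $\mu\le C$ by Lemma \ref{slopelemma}. We put
\[
\varepsilon_R=\mu(2R)^{1/2}\big(\mu(2R)-\mu(R)\big)^{1/2},\qquad\Lambda=\frac{d+4}d,\qquad\lambda=\frac{2\kappa}{d+4}.
\]
Both $\langle\D_R\rangle$ and $\langle\G_{2R}^{1/2}\D_R^{1/2}\rangle$ are at most $\varepsilon_R$.

\begin{proposition}\label{averaged}
We have
\begin{gather}
|A+3B-4V+U|\le C\varepsilon_R+CR/T,\label{V}\\
\frac{4(1-\kappa)}d\,A+(1-\lambda)(B-\Lambda A)+(1-\sigma)U\le C\varepsilon_R .\label{R}
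\end{gather}
\end{proposition}

\begin{proof}
Apply \eqref{virial} with $X=(0,\chi y)$. In the fluid $|DX|\le C$ and $|D\dv X|\le C/R$, and $D\dv X=0$ on $D_R$. On the surface $X\cdot\n=\chi\eta$, while $\partial_tX\cdot\n$ is $O(|\eta|/R)$ and vanishes outside $Q_{2R}\setminus Q_R$. By Lemma \ref{potential}, the terms containing $\varphi$ or $\beta'$ on the right of \eqref{virial} are $O(\G_{2R}^{1/2}\D_R^{1/2})$. The other terms contribute $O(\D_R)$ outside $D_R$ and $Q_R$. Hence
\begin{align*}
\frac d{dt}\int\chi\eta(\psi-\beta)\,dx&=\int_{D_R}\Big(w^2+\frac12|u|^2\Big)+\frac h2\int_{Q_R}|v_b|^2-g\int_{Q_R}\eta^2\\
&\quad+O\big(\G_{2R}^{1/2}\D_R^{1/2}\big).
\end{align*}
The integral on the left is $O(R)$ by \eqref{poincare}. Averaging in time gives \eqref{V}.

Next we average \eqref{R0}. Since $L_d/\sqrt\Lambda=2/(d+4)$, we find
\[
B-A+(1-\sigma)U\le2\kappa L_d\sqrt{AB}+C\varepsilon_R\le\lambda(\Lambda A+B)+C\varepsilon_R .
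\]
This is \eqref{R}, because $\Lambda-1-2\lambda\Lambda=4(1-\kappa)/d$.
\end{proof}

\subsection{The equations at low frequency}

Here $h<\infty$. Write $[f]=\int_{-h}^\eta f\,dy$. For $j=0,1$ define
\begin{gather*}
m_j=[(y+h)^jw],\qquad s_j=[(y+h)^jwv],\\
n_j=\frac{(h+\eta)^{j+2}-h^{j+2}}{(j+1)(j+2)},\qquad r_j=\frac{[(y+h)^{j+1}v]}{j+1},
\end{gather*}
and let
\[
\Sigma=[v\otimes v]+\Big(\frac g2\eta^2-[w^2]\Big)I .
\]

\begin{lemma}\label{laws}
The following identities hold, the last two in the sense of distributions:
\begin{gather}
\partial_t\eta+\nabla\cdot[v]=0,\qquad m_j=\partial_tn_j+\nabla\cdot r_j,\label{mass}\\
\partial_t[v]+gh\nabla\eta+\nabla\cdot\Sigma=-\nabla(\partial_tm_1+\nabla\cdot s_1),\label{momentum}\\
\partial_tv_b+g\nabla\eta+\tfrac12\nabla|v_b|^2=-\nabla(\partial_tm_0+\nabla\cdot s_0).\label{bottom}
\end{gather}
\end{lemma}

\begin{proof}
For every $C^1$ function $f$, the kinematic conditions give
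\[
\partial_t[f]+\nabla\cdot[fv]=[\partial_tf+u\cdot Df].
\]
The choices $f=1$ and $f=(y+h)^{j+1}/(j+1)$ yield \eqref{mass}.

The pressure $p=-\partial_t\phi-\frac12|u|^2-gy$ vanishes on the surface and satisfies $\partial_tu+u\cdot Du=-D(p+gy)$. Let $p_b=p|_{y=-h}$. The choices $f=v$, $f=(y+h)w$ and $f=w$ give
\begin{align*}
\partial_t[v]+\nabla\cdot[v\otimes v]&=-\nabla[p],\\
\partial_tm_1+\nabla\cdot s_1&=[w^2]+[p]-\tfrac g2(h+\eta)^2,\\
\partial_tm_0+\nabla\cdot s_0&=p_b-g(h+\eta).
\end{align*}
Eliminating $[p]$ from the first two equations, we obtain \eqref{momentum}. The third one, together with $\partial_tv_b+\nabla(\frac12|v_b|^2+p_b)=0$, gives \eqref{bottom}.
\end{proof}

\section{Proof of Theorem \ref{Main1}}

\begin{proof}
Here $c=0$ and $\sigma=\lambda$. We apply \eqref{virial} with $X=(\chi x,0)$, for which the differentiated quantity is
\[
\mathcal M(t)=-\int(\psi-\beta)\,\chi\,x\cdot\nabla\eta\,dx .
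\]
After an integration by parts, the last line of \eqref{virial} becomes
\[
-\int\Big(\frac g2\eta^2+\beta'\eta\Big)\nabla\cdot(\chi x)\,dx .
\]
Estimating the errors as in the proof of \eqref{V}, we obtain
\begin{equation}\label{Mprime}
\mathcal M'=\int_{D_R}\Big(|v|^2+\frac d2|u|^2\Big)-\frac{dg}2\int_{Q_R}\eta^2+O\big(\G_{2R}^{1/2}\D_R^{1/2}\big).
\end{equation}

We next show that $|\mathcal M|\le CR^\alpha$. Let
\[
S=1+\sup_t\|\nabla\eta\|_{L^2(Q_{2R})},\qquad\delta=\frac{\min\{1,(1-\sigma)h\}}S,\qquad\psi_\delta=\frac1\delta\int_0^\delta\phi(t,x,\eta-y)\,dy .
\]
By the Cauchy-Schwarz inequality and \eqref{slope},
\[
\|\psi-\psi_\delta\|_{L^2}\le C\delta^{1/2},\qquad\|\nabla\psi_\delta\|_{L^2}\le C\delta^{-1/2}.
\]
Write $\psi-\beta=(\psi-\psi_\delta)+(\psi_\delta-\beta)$ in $\mathcal M$, and integrate by parts in the second term. Using \eqref{poincare} we get
\[
|\mathcal M|\le CR\big(\delta^{1/2}S+\delta^{-1/2}+1\big)\le CRS^{1/2}.
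\]
In general $S\le CR^{d/2}$, and under the additional hypothesis $S\le1+M$. In both cases $|\mathcal M|\le CR^\alpha$.

Set $\varepsilon=\varepsilon_R+R^\alpha/T$. The average of \eqref{Mprime} is
\[
A+\frac d2(A+B)-dV=O(\varepsilon).
\]
We multiply this by $4$ and subtract $d$ times the relation $A+3B-4V+U=O(\varepsilon)$, which is \eqref{V}. The result is
\begin{equation}\label{keyzero}
B-\Lambda A=-U+O(\varepsilon).
\end{equation}
When \eqref{keyzero} is inserted in \eqref{R}, the terms in $U$ cancel because $\sigma=\lambda$. Thus $A\le C\varepsilon$. Then \eqref{keyzero} gives $B+U\le C\varepsilon$, and \eqref{V} gives $V\le C\varepsilon$. Therefore
\[
\mu(R)\le C\mu(2R)^{1/2}\big(\mu(2R)-\mu(R)\big)^{1/2}+CR^\alpha/T .
\]

We finish with the hole filling argument of Widman \cite{Wi}. Young's inequality gives $\mu(R)\le C(\mu(2R)-\mu(R))+CR^\alpha/T$. Hence, for some $\omega\in[3/4,1)$ independent of $R$ and $T$,
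\[
\mu(R)\le\omega\,\mu(2R)+CR^\alpha/T\qquad\text{for all }R\ge R_0 .
\]
The theorem is trivial if $T<R^\alpha$. Otherwise choose the integer $k\ge0$ with $(2^kR)^\alpha\le T<(2^{k+1}R)^\alpha$. Since $2^\alpha\omega\ge3/2$, iteration yields
\[
\mu(R)\le\omega^k\mu(2^kR)+C\frac{R^\alpha}T\sum_{j<k}(2^\alpha\omega)^j\le C\omega^k\le C\Big(\frac{R^\alpha}T\Big)^\gamma,
\]
where $\gamma$ is defined by $2^{-\alpha\gamma}=\omega$.
\end{proof}

\section{Proof of Theorem \ref{Main2}}

In this section $h<\infty$, and we set
\[
\varepsilon=\big(\mu(3R^3)-\mu(R)\big)^{1/2}+R^3/T .
\]
Since $\mu$ is bounded, $\varepsilon_R+R/T\le C\varepsilon$. We first show that the zero mode of the quadratic flux nearly vanishes in each direction in which the linear system degenerates.

\begin{proposition}\label{zeromode}
Let $\nu\in\R^d$ be a unit vector.
\begin{enumerate}
\item[(i)] If $c\cdot\nu=\sqrt{gh}$, then $A_\nu+V-B=O(\varepsilon)$.
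\item[(ii)] If $c\cdot\nu=0$, then $A_\nu+V-B-\frac12U=O(\varepsilon)$.
\end{enumerate}
\end{proposition}

\begin{proof}
In case (i) put
\[
W=\sqrt{gh}\,\eta+\nu\cdot[v],\qquad\ell=\sqrt{gh}\,[v]+gh\,\eta\,\nu,\qquad q=\Sigma\nu,
\]
and $(m,s,n,r)=(m_1,s_1,n_1,r_1)$. In case (ii) put
\[
W=\nu\cdot([v]-hv_b),\qquad\ell=0,\qquad q=\Sigma\nu-\frac h2|v_b|^2\nu,
\]
and $(m,s,n,r)=(m_1,s_1,n_1,r_1)-h(m_0,s_0,n_0,r_0)$. In both cases Lemma \ref{laws} gives
\begin{equation}\label{balance}
\partial_tW+\nabla\cdot(\ell+q)=-\partial_\nu(\partial_tm+\nabla\cdot s),\qquad m=\partial_tn+\nabla\cdot r,
\end{equation}
and the hypothesis on $c\cdot\nu$ gives
\begin{equation}\label{char}
(\ell-cW)\cdot\nu=0 .
\end{equation}
The quantity to be estimated is $\langle\int_{Q_R}q\cdot\nu\rangle$.

Let $e=[|u|^2]+\frac g2\eta^2+h|v_b|^2$, so that $\G_R=\int_{Q_R}e$ and $\int_{\R^d}e\le C$. Because $\eta$ is bounded,
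\begin{equation}\label{pointwise}
|W|+|\ell|+|m|+|n|+|r|\le Ce^{1/2},\qquad|q|+|s|\le Ce .
\end{equation}

Let $z=x-ct$. If $d=2$, choose a unit vector $\tau\perp\nu$ and define
\[
f=(z\cdot\nu)\,\theta\Big(\frac{z\cdot\nu}R\Big)\,\theta\Big(\frac{z\cdot\tau}{R^3}\Big).
\]
If $d=1$, omit the last factor, and all terms containing $\tau$ below. Then $f=z\cdot\nu$ on $Q_R$. The support of $f$ lies in $Q_{3R^3}$ and has measure at most $CR^4$. Furthermore
\[
|f|\le CR,\qquad|\nabla f|+|\nabla^2f|\le C,\qquad|\partial_\tau f|+|\nabla^3f|\le CR^{-2}.
\]
The ratio of the two lengths in $f$ was chosen so that
\begin{equation}\label{L2}
\|\partial_\tau f\|_{L^2}+\|\nabla^3f\|_{L^2}\le C .
\end{equation}

Put $f_1=c\cdot\nabla\partial_\nu f$, and note that $\partial_tf=-c\cdot\nabla f$. From \eqref{balance} we obtain
\begin{gather*}
\frac d{dt}\int(fW-m\,\partial_\nu f)=\int\nabla f\cdot(q+\ell-cW)-\int\nabla\partial_\nu f\cdot s+\int f_1m,\\
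\int f_1m=\frac d{dt}\int f_1n+\int\nabla f_1\cdot(cn-r).
\end{gather*}
Using \eqref{char}, we arrive at
\begin{equation}\label{tested}
\begin{aligned}
\frac d{dt}\int(fW-m\,\partial_\nu f-f_1n)&=\int\nabla f\cdot q-\int\nabla\partial_\nu f\cdot s\\
&\quad+\int\partial_\tau f\,(\ell-cW)\cdot\tau+\int\nabla f_1\cdot(cn-r).
\end{aligned}
\end{equation}
On $Q_R$ the first integrand on the right equals $q\cdot\nu$, and the other three vanish. By \eqref{pointwise}, the first two contribute $O(\G_{3R^3}-\G_R)$ outside $Q_R$. By \eqref{pointwise} and \eqref{L2}, the last two contribute $O((\G_{3R^3}-\G_R)^{1/2})$. The integral on the left is $O(R^3)$, by \eqref{pointwise} and the Cauchy-Schwarz inequality. Averaging \eqref{tested} in time, and recalling that $\G$ is bounded, we conclude that $\langle\int_{Q_R}q\cdot\nu\rangle=O(\varepsilon)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main2}]
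Suppose first that $d=2$. After a rotation, $c=(F\sqrt{gh},0)$ with $F\ge1$. Write $A_1$ and $A_2$ for the values of $A_\nu$ in the coordinate directions, so that $A=A_1+A_2$. We apply part (i) of Proposition \ref{zeromode} to the vectors $\nu=(F^{-1},\pm\sqrt{1-F^{-2}})$ and take the mean of the two relations. We apply part (ii) to $\nu=(0,1)$. Together with \eqref{V}, this gives
\begin{align*}
A_2+F^{-2}(A_1-A_2)+V-B&=O(\varepsilon),\\
A_2+V-B-\tfrac12U&=O(\varepsilon),\\
A+3B-4V+U&=O(\varepsilon).
\end{align*}
The first two relations show that $2(A_2-A_1)=F^2U+O(\varepsilon)$. The last two show that $B=A+4A_2-U+O(\varepsilon)$. Since $4A_2=2A+2(A_2-A_1)$, it follows that
\begin{equation}\label{key}
B-3A=(F^2-1)\,U+O(\varepsilon).
\end{equation}
If $d=1$, part (i) with $\nu=c/|c|$ reads $A+V-B=O(\varepsilon)$, and \eqref{V} then gives $B-5A=U+O(\varepsilon)$.

In both dimensions we have proved that $B-\Lambda A\ge-C\varepsilon$. Now \eqref{R} implies $A+U\le C\varepsilon$, and then $B\le C\varepsilon$. By \eqref{V}, also $V\le C\varepsilon$. Hence
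\begin{equation}\label{holes}
\mu(R)\le C\big(\mu(3R^3)-\mu(R)\big)^{1/2}+CR^3/T\qquad\text{for all }R\ge R_0 .
\end{equation}

Fix $R_0\le R\le T^{1/4}$. For $j\ge1$ let $R_j=R^{4^{j-1}}$, so that $3R_j^3\le R_{j+1}$. Let $J$ be the largest integer with $R_{J+1}\le T$. Then $J\ge1$, and
\[
J\ge\frac12\log_4\frac{\log T}{\log R}.
\]
Since $\mu$ is bounded and nondecreasing, there is $j\in\{1,\dots,J\}$ with $\mu(R_{j+1})-\mu(R_j)\le C/J$. For this $j$ we have $R_j^3/T\le T^{-1/4}\le R_J^{-1}\le CJ^{-1/2}$. Applying \eqref{holes} with radius $R_j$, we obtain
\[
\langle\E_R\rangle\le\mu(R)\le\mu(R_j)\le CJ^{-1/2},
\]
which is the desired estimate.
\end{proof}

\section{Proof of Theorem \ref{Main3}}

\begin{proof}
For (i), let
\[
R(T)=R_0+R+\sup_{0\le t\le T}|x_0(t)-ct| .
\]
For $0\le t\le T$, the energy in $\{|x-x_0(t)|\le R,\ y\ge-R\}$ is at most $\E_{R(T)}(t)$. The hypothesis on $x_0$ says that $\log R(T)/\log T\to0$ as $T\to\infty$. So the bound in Theorem \ref{Main1} or \ref{Main2}, taken with radius $R(T)$, tends to zero.

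For (ii), condition \eqref{breather} implies that the continuous nonnegative function $\E_R$ has period $P$. By (i) with $x_0(t)=ct$, its mean over a period is zero. Thus $\E_R\equiv0$ for every $R$, and therefore $\eta\equiv0$ and $u\equiv0$.
\end{proof}

\end{document}
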